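\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{natbib,amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Leb}{\mathrm{Leb}}

\title{The diameter and the intrinsic scaling limit of the planar minimum spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graph distances in the minimum spanning tree of the triangular lattice, as defined by Garban, Pete and Schramm. We show that there is an exponent $s$ such that the diameter and the typical distances of a disc of radius $n$, measured in the tree, are of the same order $n^{s+o(1)}$. This establishes the existence of the planar optimal path exponent of statistical physics. We also prove that the tree, with its rescaled graph distance and counting measure, converges in the Gromov--Hausdorff--Prokhorov sense to a self-similar random real tree. Distances in the limit are Minkowski contents. The proof rests on a way of gluing pieces of optimal paths by monotone changes of the weights, and on a measure-preserving exchange between two independent trees.
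\end{abstract}

\section{Introduction}
\subsection{The model}
Consider a finite connected graph whose edges are totally ordered, for instance by distinct capacities. Its minimum spanning tree (MST) consists of the edges whose endpoints cannot be joined by a path of smaller edges. When the order is random, the basic global questions are how long the paths of this tree are, and whether the tree has a scaling limit as a metric space.

These questions have been answered for mean-field graphs. \citet{ABR} showed that the MST of the complete graph has diameter of order $n^{1/3}$, and \citet{ABGM} constructed its scaling limit. \citet{Saf} extended the estimate on the diameter to inhomogeneous weights and obtained the order of typical distances. Scaling limits for random $3$-regular graphs and for heavy-tailed weights are due to \citet{AS} and \citet{BS}.

In this paper we answer both questions in the plane. Let $\TT\subset\CC$ be the triangular lattice with unit mesh and a vertex at $0$. Give its vertices independent labels $U_v$, uniform on $[0,1]$. Following \citet{GPSb}, order the edges $\{u,v\}$ lexicographically by
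$$\big(\max(U_u,U_v),\ \min(U_u,U_v)\big).$$
Let $T$ be the set of edges whose endpoints cannot be joined by a path of smaller edges. Almost surely $T$ is a spanning tree of $\TT$. We write $T[a,b]$ for its path from $a$ to $b$, and $d_T(a,b)$ for the number of edges of that path.

\subsection{Notations and main results}
For $z\in\CC$, let $[z]$ be a vertex closest to $z$, and let $B(z,r)$ be the set of vertices within Euclidean distance $r$ of $z$. Put $A(z;r,R)=B(z,R)\setminus B(z,r)$. When $z=0$ we write $B_r$ and $A(r,R)$. A boundary vertex of a ball is one with a neighbour outside it. For real $n\ge1$, our normalization is
$$L_n=\EE\big|T[0,[8n]]\cap A(2n,4n)\big|.$$

\begin{Theorem}\label{exponent}
There exists $s\in[1,2)$ such that $L_{\lambda n}/L_n\to\lambda^s$ for every $\lambda>0$. In particular $L_n=n^{s+o(1)}$. For distinct $x,y\in\CC$,
$$d_T([nx],[ny])/L_n$$
converges in law to an almost surely positive and finite variable. If $\Delta_n=\max_{a,b\in B_n}d_T(a,b)$, then $\Delta_n/L_n$ and $L_n/\Delta_n$ are tight.
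\end{Theorem}

Let $\mathcal T_n$ be the tree $T$ rooted at $0$, in which each edge is a segment of length $1/L_n$ and each vertex has mass $\sqrt3/(2n^2)$. It follows from \citet{GPSb} that the sets $n^{-1}T[[nx],[ny]]$ converge jointly in law to compact sets $\gamma_{xy}$. Let $\gamma_{xy}^{\varepsilon}$ be the $\varepsilon$-neighbourhood of $\gamma_{xy}$.

\begin{Theorem}\label{limit}
As $n\to\infty$, $\mathcal T_n$ converges in law, for the pointed local Gromov--Hausdorff--Prokhorov (GHP) topology, to a random measured real tree $(\mathcal T,d,\mu)$. For every $\lambda>0$, $(\mathcal T,\lambda^sd,\lambda^2\mu)$ has the same law as $(\mathcal T,d,\mu)$.

The convergence holds jointly with that of the paths and of the distances $d_T([nx],[ny])/L_n$, for any finite set of pairs $(x,y)$. The limit of such a distance is
$$d(x,y)=\lim_{\varepsilon\to0}\frac{\Leb(\gamma_{xy}^{\varepsilon})}{g(\varepsilon)}\qquad\text{in probability},$$
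where $g$ is deterministic and $c\,\varepsilon^{2-s}\le g(\varepsilon)\le C\varepsilon^{2-s}$ for $\varepsilon\le1$.
\end{Theorem}

We use the local GHP metric of \citet{ADH}, which is complete. Throughout, $c$ and $C$ are positive constants that depend only on the parameters shown as subscripts, and $\asymp$ denotes equality up to such constants.

\subsection{Further discussion and related work in statistical physics}
The paths of the MST are the optimal paths of the strong disorder regime. Their length on lattices was studied by \citet{CMB}, and on random networks by many authors, see \citet{Bra}. Simulations in the plane give an exponent close to $1.22$. Theorem \ref{exponent} shows that such an exponent exists. We do not determine its value.

Earlier rigorous work on planar scaling limits concerns the MST as a collection of unparametrized curves. \citet{ABNW} constructed subsequential limits and showed that the dimensions of their curves are strictly between $1$ and $2$. \citet{GPSb} proved convergence on $\TT$. That topology does not record the number of edges of a path. To our knowledge, Theorem \ref{limit} is the first scaling limit for the graph distance of a lattice MST outside the mean-field regime. For the planar uniform spanning tree, the corresponding results are due to \citet{Ken}, \citet{BCK}, \citet{LV} and \citet{HS}. They rely on loop-erased random walk, for which the MST has no known substitute.

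Our proof borrows three ideas from percolation. The iteration in Theorem \ref{qm} is modelled on the arm separation argument of \citet{Kes}. Lemma \ref{simple} is a variant of the stability lemma of \citet{GPSa}, and its proof follows theirs. The second moment comparison between a microscopic and a mesoscopic count is the scheme used by \citet{GPS13} for pivotal points.

The difficulty specific to the MST is that belonging to a long path is not an arm event at any one percolation level, and has no monotonicity. Sections \ref{secglue} and \ref{secswap} address this. The first proves that the probability of this event is quasi-multiplicative. The second proves that conditioning on it leaves distant scales almost independent.

\section{First ingredients of the proof}
A vertex is $p$-\emph{open} if its label is at most $p$, and $p$-\emph{closed} otherwise. An edge, path or circuit is $p$-open, or $p$-closed, if all its vertices are. A $p$-open edge is smaller than every edge that is not $p$-open.

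\subsection{Deterministic facts}
Below, $G$ is $\TT$ or a finite connected subgraph, the labels are distinct, and $T=T(G)$ is defined as before. If $G=\TT$, we assume that every finite set is surrounded by a $1/2$-open circuit and by a $1/2$-closed circuit. This holds almost surely, and remains true when finitely many labels are changed.

\begin{Lemma}\label{det}
The graph $T$ is a spanning tree of $G$, and the following hold.
\begin{enumerate}[(i)]
\item If $a$ and $b$ are joined by a path of edges smaller than $e$, then $T[a,b]$ is such a path. The same holds for $p$-open paths.
\item A path of $T(G)$ contained in a subgraph $G'$ is a path of $T(G')$.
\item If $a$ and $b$ are surrounded by a $p$-open circuit, itself surrounded by a $p$-closed circuit, then $T[a,b]$ stays inside the latter.
\item Let $O$ be a $p$-open circuit and $e$ an edge that is not $p$-open. If the ends of $e$ are joined by a path of smaller edges, then they are joined by one that stays on $O$ or on the side of $O$ containing $e$.
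\item Let $N$ be a union of $p$-open clusters. Consider a walk from $a$ to $b$, each edge of which belongs to $T$ or has both ends in $N$. Then an edge with an end outside $N$ belongs to $T[a,b]$ if and only if the walk uses it an odd number of times.
\end{enumerate}
\end{Lemma}
\begin{proof}
For finite $G$, the first claim, (i) and (ii) are classical. For (iii), the part of $T[a,b]$ between its first and last visits to the open circuit is $p$-open by (i), and the rest is inside that circuit. By (ii) and (iii), $T(B_R)[a,b]$ does not depend on $R$ for large $R$, which extends these statements to $\TT$.

For (iv), replace each excursion on the other side by an arc of $O$. For (v), replace each edge inside $N$ by the tree path between its ends, which stays in $N$ by (i). The result is a walk in $T$, and such a walk uses exactly the edges of $T[a,b]$ an odd number of times.
\end{proof}

\subsection{Known results}
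A \emph{crossing} of an annulus is a path in it from its inner to its outer boundary. Let $\alpha(r,R)$ be the probability that two distinct $1/2$-open clusters of $A(r,R)$ contain crossings, with $\alpha(r,R)=1$ if $R\le2r$. For large $\ell$, put
$$w(\ell)=\frac{1}{\ell^2\alpha(1,\ell)},\qquad p^{\pm}(\ell)=\frac12\pm w(\ell).$$
The next theorem collects results of \citet{Kes} and \citet{SW}, see also \citet{Nol}. It uses that the four-arm exponent is $5/4$, and that the correlation length at $p^\pm(\ell)$ is of order $\ell$.

\begin{Theorem}\label{perc}
\begin{enumerate}[(i)]
\item For $1\le r\le r'\le R$, we have $\alpha(r,r')\alpha(r',R)\asymp\alpha(r,R)$ and $c(r/R)^{4/3}\le\alpha(r,R)\le C(r/R)^{6/5}$.
\item (RSW) Let $p\in[p^-(\ell),p^+(\ell)]$. A rectangle of aspect ratio at most $\lambda$, with sides between $2$ and $\lambda\ell$, is crossed lengthwise by a $p$-open path with probability at least $c_\lambda$. The same holds for $p$-closed paths.
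\item For $R\ge\ell$, with probability at least $1-Ce^{-cR/\ell}$, the annulus $A(R,2R)$ contains a $p^+(\ell)$-open circuit and a $p^-(\ell)$-closed circuit.
\end{enumerate}
\end{Theorem}

Circuits in an annulus are always understood to surround its hole. We need the following part of Theorem 1.1 of \citet{GPSb}.

\begin{Theorem}\label{gps}
The set of all paths of $n^{-1}T$ converges in law as $n\to\infty$. The topology is the Hausdorff topology on sets of curves in the Riemann sphere, curves being compared uniformly up to reparametrization.
\end{Theorem}

Our last tool is a consequence of the Harris inequality and of the coupling theorem of \citet{Str}.

\begin{Lemma}\label{resample}
Let $U$ be a family of independent labels, and let $Z,Y$ be disjoint finite sets of indices. Let $\cB=\cB_Z\cap\cB_Y$ have positive probability, where $\cB_Z$ depends on the labels in $Z$ and is preserved by lowering them, and $\cB_Y$ depends on those in $Y$ and is preserved by raising them. Then $U$ can be coupled with $U'$ of law $\PP(\cdot\mid\cB)$ so that
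\begin{equation}\label{mono}
U'\le U\text{ on }Z,\qquad U'\ge U\text{ on }Y,\qquad U'=U\text{ elsewhere}.
\end{equation}
In particular, if $U\in F$ implies $U'\in F'$, then $\PP(F')\ge\PP(\cB)\PP(F)$.
\end{Lemma}

\subsection{The near-critical window}
Call an annulus $\ell$-\emph{simple} if any two of its $p^+(\ell)$-open crossings intersect or are joined by a $p^-(\ell)$-open path in the annulus. This property passes from an annulus to any larger annulus whose crossings must cross it. We will often use the following consequence of Lemma \ref{det}(i).
\begin{quote}
(S) Let $A(z;r,R)$ be $\ell$-simple. A $p^+(\ell)$-open path of an MST with both ends outside $B(z,R)$ is $p^-(\ell)$-open from just before its first visit to $B(z,r)$ until just after its last visit.
\end{quote}

\begin{Lemma}\label{simple}
For $1\le r\le R\le\ell$, the probability that $A(z;r,R)$ is not $\ell$-simple is at most $C(r/R)^{6/5}$.
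\end{Lemma}
\begin{proof}
Let $E^\pm$ be the set of $p^\pm(\ell)$-open edges. Let $W(z;r,R)$ be the event that some edge set $\omega$ with $E^-\subset\omega\subset E^+$ has two distinct crossing clusters in the annulus. If two crossings violate simplicity, then adding their edges to $E^-$ gives such a set. It is therefore enough to bound $b(r,R)=\sup_z\PP(W(z;r,R))$, which we set to $1$ if $R\le 2r$. We may assume that $R\le c_0\ell$ for a small constant $c_0$.

Starting from $\omega$, change the edges of $A(z;4r,R/4)$ one at a time to their state at level $1/2$. If two crossing clusters always remain, then this smaller annulus has two crossing clusters at level $1/2$.

Otherwise, consider the first change that destroys the property. It either merges two crossing clusters, or splits one into a part touching the inner boundary and a part touching the outer boundary. The changed edge has an end $v$ with label in $(p^-(\ell),p^+(\ell)]$. With $m=|v-z|$, the events $W(v;1,m/4)$, $W(z;r,m/2)$ and $W(z;2m,R)$ all occur. They are independent of each other and of $U_v$. Hence
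$$b(r,R)\le C_0\,\alpha(r,R)+2w(\ell)\sup_z\sum_{v\in A(z;4r,R/4)}b(1,m/4)\,b(r,m/2)\,b(2m,R),$$
where $C_0$ is large enough to cover the case $R\le 100r$.

We prove $b\le2C_0\alpha$ by induction on the scale of $R$ and, for each $R$, by downward induction on the scale of $r$. By Theorem \ref{perc}(i) and the induction hypothesis, the last term is at most
$$C\,w(\ell)R^2\alpha(1,R)\,\alpha(r,R)\le C(R/\ell)^{2/3}\alpha(r,R).$$
This is at most $C_0\alpha(r,R)$ if $c_0$ is small.
\end{proof}

Suppose that $R/r$ is large, and put $\lambda=(R/r)^{1/40}$ and $\ell=R/\lambda$. We call $A(z;r,R)$ a \emph{screen}, of \emph{level} $p^-(\ell)$, if:
\begin{itemize}
\item for some $m$, both $A(z;r,m)$ and $A(z;m,\ell)$ are $\ell$-simple;
\item $A(z;R/4,R/2)$ contains a $p^+(\ell)$-open circuit and a $p^-(\ell)$-closed circuit.
\end{itemize}

\begin{Lemma}\label{screen}
The annulus $A(z;r,R)$ is a screen with probability at least $1-C(r/R)^{1.14}$. If it is a screen, $G\supset B(z,R)$ and $a,b\notin B(z,R/2)$, then:
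\begin{enumerate}[(i)]
\item $T[a,b]$ is $p^-(\ell)$-open between its first and last visits to $B(z,r)$;
\item $T[a,b]\setminus B(z,R)$ does not depend on the labels in $B(z,r)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Cut $A(z;r,\ell)$ into $39$ annuli of ratio $\lambda$. By Lemma \ref{simple}, fewer than two of them are simple with probability at most $C\lambda^{-38\cdot6/5}=C(r/R)^{1.14}$. Theorem \ref{perc}(iii) provides the circuits.

Write $\gamma=T[a,b]$ and $p^\pm=p^\pm(\ell)$. Between its first and last visits to the open circuit, $\gamma$ is $p^+$-open. By (S), all its edges touching $B(z,m)$ lie in one $p^-$-open subpath. This gives (i).

Now change the labels in $B(z,r)$, and let $T'$ be the new tree. We claim that every edge $e$ of $\gamma$ that is not $p^-$-open is in $T'$. Indeed, a path of smaller edges joining its ends can be rerouted to avoid $B(z,r)$. If $e$ is $p^+$-open, this follows from the simplicity of $A(z;r,m)$, and otherwise from Lemma \ref{det}(iv). The $p^-$-open edges of $\gamma$ outside the closed circuit are also in $T'$, since their clusters have not changed.

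If $\gamma$ visits $B(z,r)$, use the simplicity of $A(z;r,m)$ to bypass these visits by a $p^-$-open path. Then apply Lemma \ref{det}(v) in $T'$, with $N$ the union of the $p^-$-open clusters inside the closed circuit. This gives (ii).
\end{proof}

\section{Gluing pieces of optimal paths}\label{secglue}
Let $I(t,R)$ be the event that some path of $T(B_R)$ between two boundary vertices meets $B_t$. Let $\widehat I(t,R)$ be the event that $I(t,R)$ holds for some choice of the labels in $B_t$. Denote their probabilities by $\pi(t,R)$ and $\widehat\pi(t,R)$, both equal to $1$ if $R\le t$ or $R<1$. We write $\pi(R)=\pi(0,R)$.

By Lemma \ref{det}(ii), $I(t,R)$ decreases with $R$, and it occurs whenever a path of $T$ with ends outside $B_R$ meets $B_t$. If $t\le r\le r'\le R$ and $F$ depends on the labels in $A(r,r')$, independence gives
\begin{equation}\label{sub}
\PP(I(t,R)\cap F)\le\pi(t,r)\,\PP(F)\,\widehat\pi(r',R).
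\end{equation}
The aim of this section is a converse inequality.

\subsection{Construction of the pattern}
Fix a large number $M$. For a scale $\rho$, put $r=\rho/M$, and let $q_1$ be the level associated with the screen $A(2r,\rho)$. We will choose three lengths $h\ll h'\ll\ell_0\ll r$, whose ratios to $\rho$ depend only on $M$. Put $q_0=p^-(\ell_0)$ and $q_2=p^+(\ell_0)$, so that $q_0<q_1<q_2$.

Call $z\in\CC$ \emph{tame} if $A(z;10h,h')$ and $A(z;10h',\ell_0)$ are $\ell_0$-simple. Define two events.
\begin{itemize}
\item $\cG^-(\rho)$: the annulus $A(2r,\rho)$ is a screen, $A(r/4,r/2)$ contains a $q_0$-closed circuit, and every $z$ with $|z|=r$ is tame.
\item $\cG^+(\rho)$: the annulus $A(\rho,2\rho)$ contains a $q_1$-closed circuit, $A(5\rho,10\rho)$ contains a $q_2$-open circuit, and every $z$ with $|z|=4\rho$ is tame.
\end{itemize}
They depend on the labels in $A(r/4,\rho)$ and $A(\rho,10\rho)$ respectively. By Lemma \ref{simple} and a union bound over nets of the two circles, tameness fails with probability at most
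$$C\frac{\rho}{h'}\Big(\frac{h'}{\ell_0}\Big)^{6/5}+C\frac{\rho}{h}\Big(\frac{h}{h'}\Big)^{6/5}.$$
So for every large $M$ we can choose $\ell_0$, then $h'$, then $h$, in such a way that
\begin{equation}\label{good}
\PP(\cG^\pm(\rho))\ge1-M^{-1.1}\qquad\text{for all }\rho\ge\rho_0(M).
\end{equation}

We now describe the two pieces to be glued.
\begin{itemize}
\item An \emph{inner path} is a path $\sigma\subset B_r$ that joins two boundary vertices $u_1,u_2$ of $B_r$ and meets $B_{r/4}$. We require it to be part of a $q_1$-open path of $T(B_{2r})$ between two boundary vertices of $B_{2r}$.
\item Let $G\supset B_{11\rho}$ be a ball or $\TT$, and let $a,b\notin B_{10\rho}$. An \emph{outer path} is a path $\gamma$ that meets $B_\rho$ and equals $T(G)[a,b]$ for some choice of the labels in $B_\rho$. Statements about $\gamma$ refer to that choice. Let $u_3$ and $u_4$ be its first and last vertices in $B_{4\rho}$.
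\end{itemize}
Round each $u_i$ to a point $z_i$ of a fixed net of the corresponding circle, with $|u_i-z_i|\le h/2$. There are at most $C_M$ possibilities for $(z_1,\dots,z_4)$.

Suppose that $\cG^-(\rho)$ and $\cG^+(\rho)$ hold. Between its first and last visits to the $q_2$-open circuit, $\gamma$ is $q_2$-open. Thus (S) applies to both paths:
\begin{equation}\label{low}
\begin{array}{c}
\text{the edges of $\sigma$ (for $i=1,2$) or of $\gamma$ (for $i=3,4$)}\\
\text{that touch $B(z_i,10h')$ lie in one $q_0$-open subpath.}
\end{array}
\end{equation}
Neither $\sigma$ nor $\gamma[u_3,u_4]$ is $q_0$-open, because of the closed circuits. Hence $|z_1-z_2|>5h'$ and $|z_3-z_4|>5h'$.

Choose smooth curves in $\{r\le|z|\le4\rho\}$ from $z_1$ to $z_3$ and from $z_2$ to $z_4$, whose $20h$-neighbourhoods are disjoint embedded strips. We take them radial within distance $h'$ of the circles of radii $r$, $\rho$ and $4\rho$. They cross $|z|=\rho$ only at $-\rho$ and $\rho$ respectively. Their parts inside that circle depend only on $(z_1,z_2)$, and their parts outside only on $(z_3,z_4)$. All these choices scale with $\rho$.

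Let $Z$ be the set of vertices within distance $2h$ of the curves, and let $Y=A(r,4\rho)\setminus Z$. The set $Y$ fills two Jordan domains. We say that a labelling \emph{displays the pattern} if:
\begin{itemize}
\item each of the two strips of $Z$ contains a connected $q_0$-open set, which includes a circuit in $A(z_i;h,2h)$ for both ends $z_i$ of the strip;
\item each of the two domains of $Y$ contains a $q_2$-closed circuit, which surrounds all points of the domain at distance more than $h$ from its boundary.
\end{itemize}
This event has the form required in Lemma \ref{resample}. By RSW and the Harris inequality, its probability is at least $c_M$.

\begin{Lemma}\label{glue}
Let $U$ satisfy $\cG^-(\rho)\cap\cG^+(\rho)$, with an inner path $\sigma$ and an outer path $\gamma$ from $a$ to $b$. Let $U'$ display the corresponding pattern and satisfy \eqref{mono}. Then the MST $T'$ of $(G,U')$ satisfies
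$$T'[a,b]\cap B_{r/4}=\sigma\cap B_{r/4}.$$
\end{Lemma}
\begin{proof}
Call $H_i=B(z_i,10h)$ a \emph{hole}. Remove the four holes, the two closed circuits of the pattern and the interiors of these circuits. The remaining vertices split into four mutually non-adjacent sets:
\begin{itemize}
\item an inner piece, contained in $B_{r+h}$, which touches no holes other than $H_1,H_2$;
\item an outer piece, contained in $\{|z|\ge4\rho-h\}$, which touches no holes other than $H_3,H_4$;
\item two channels, one touching only $H_1,H_3$ and the other only $H_2,H_4$.
\end{itemize}
A path that is $q_2$-open for $U'$ cannot meet the two circuits. The inner and outer pieces, together with their neighbours, avoid $Z$. So $U\le U'$ on them.

Call an edge of $\sigma$, $\gamma[a,u_3]$ or $\gamma[u_4,b]$ \emph{high} if it is not $q_0$-open for $U$. These three paths avoid $Y$. By \eqref{low}, a high edge is at distance more than $h'$ from the points $z_i$, and its labels have not changed. We show that every high edge $e$ is in $T'$. Suppose instead that its ends are joined by a path $P$ of edges smaller than $e$ for $U'$.

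\medskip\noindent\emph{High edges of $\gamma$.}
If $e$ is not $q_2$-open, it lies outside the $q_2$-open circuit of $\cG^+(\rho)$. Lemma \ref{det}(iv) then contradicts the fact that $e$ belongs to the old tree.

Let $e$ be $q_2$-open. Removing $e$ cuts the old tree into two parts, and we let $S$ be the part containing $\gamma[u_3,u_4]$. By Lemma \ref{det}(i), a path of edges smaller than $e$ for $U$ stays in one part. If it crosses $A(z_i;10h,h')$ for $i=3$ or $4$, then by tameness it meets $\gamma[u_3,u_4]$ or is joined to it by a $q_0$-open path. It therefore lies in $S$.

Now follow $P$ from the end of $e$ that is not in $S$. Until it meets a hole, it stays in the outer piece and its edges are smaller than $e$ for $U$. So it can reach neither a hole nor the other end of $e$, a contradiction.

\medskip\noindent\emph{No $q_1$-open path joins $H_3$ to $H_4$ through the outer piece.}
Such a path would be $q_1$-open for $U$. By tameness it would meet, or be joined by $q_0$-open paths to, both $\gamma[a,u_3]$ and $\gamma[u_4,b]$. Then $\gamma[u_3,u_4]$ would be $q_1$-open. But it crosses the $q_1$-closed circuit of $\cG^+(\rho)$.

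\medskip\noindent\emph{High edges of $\sigma$.}
Here $e$ and $P$ are $q_1$-open. Removing $e$ cuts the old tree $T(B_{2r})$ into parts $S_1\ni u_1$ and $S_2\ni u_2$. For $i=1,2$, the piece of $\sigma$ in $S_i$ crosses $A(z_i;10h,h')$. As before, any path in $B_{2r}$ of edges smaller than $e$ for $U$ that crosses this annulus lies in $S_i$.

It follows that $P$, followed from its end in $S_i$, meets a hole, and that the first hole it meets is $H_i$. So $P$ contains a path from $H_1$ to $H_2$. Such a path must cross the inner piece from $H_1$ to $H_2$, or the outer piece from $H_3$ to $H_4$. A crossing of the first kind would lie in both $S_1$ and $S_2$, and the second kind has been excluded. This is a contradiction.

\medskip\noindent\emph{Conclusion.}
By \eqref{low}, the ends of the three paths at the vertices $u_i$ are $q_0$-open and cross the small open circuits of the pattern. So for $U'$ there are $q_0$-open paths from $u_3$ to $u_1$ and from $u_2$ to $u_4$. Together with $\gamma[a,u_3]$, $\sigma$ and $\gamma[u_4,b]$, they form a walk from $a$ to $b$.

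Let $N$ be the union of the $q_0$-open clusters of $U'$ outside the $q_0$-closed circuit of $\cG^-(\rho)$. An edge of the walk that is not inside $N$ is either high, or a $q_0$-open edge of $\sigma$ whose cluster has not changed. In both cases it is in $T'$. Lemma \ref{det}(v) finishes the proof.
\end{proof}

On $I(t,\rho)\cap\cG^-(\rho)$ with $t\le r/4$, Lemma \ref{screen}(i) provides an inner path meeting $B_t$. Let $\pi^*(t,\rho)$ be the probability of this event. The event is independent of the labels outside $B_\rho$. Choose the most likely value of $(z_1,\dots,z_4)$ and apply Lemmas \ref{resample} and \ref{glue}. For any set $\mathcal P$ of pairs of vertices outside $B_{10\rho}$, and any $\rho\ge\rho_1:=\max(\rho_0,4Mt)$, we obtain
\begin{equation}\label{super}
\PP\big(\exists(a,b)\in\mathcal P:\ T[a,b]\cap B_t\ne\emptyset\big)\ge c_M\,\pi^*(t,\rho)\,\PP\big(\cG^+(\rho),\ \exists\text{ outer path with ends in }\mathcal P\big).
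\end{equation}

\subsection{Quasi-multiplicativity}
\begin{Theorem}\label{qm}
Let $R\ge1$ and $0\le t\le R$.
\begin{enumerate}[(i)]
\item We have $\pi(t,R)\ge c(t+1)/R$, and $\pi(t,m)\le C(R/m)\,\pi(t,R)$ for $0<m\le R$.
\item For vertices $a,b$ with $|a-b|\ge6R$,
$$\sum_{z\in A(a;2R,4R)}\PP\big(T[a,b]\cap B(z,t)\ne\emptyset\big)\asymp R^2\pi(t,R).$$
\item For $t\le m\le R$, we have $\pi(t,m)\,\widehat\pi(m,R)\asymp\pi(t,R)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $R\Phi$ be the sum in (ii). Clearly $\Phi\le CR\,\pi(t,R)$. Also $\Phi\ge c(t+1)$, because $T[a,b]$ crosses the annulus. So (i) and (ii) will follow from
\begin{equation}\label{phi}
\rho\,\pi(t,\rho)\le C\Phi\qquad\text{for all }\rho\le R.
\end{equation}

Let $\rho_1\le\rho\le R/10$. Call $z$ good if the translate of $\cG^+(\rho)$ to $z$ occurs. In each coset of the sublattice $\lfloor\rho\rfloor\TT$, the points of $A(a;2R,4R)$ within distance $\rho$ of $T[a,b]$ contain a self-avoiding path with $k=\lfloor R/\rho\rfloor$ points. Goodness has range of dependence $20\rho$. By \eqref{good}, the probability that some such path in the annulus has fewer than $k/2$ good points is at most $Ck^2\,12^kM^{-ck}$. We fix $M$ so large that this is at most $1/2$ for all $k\ge1$, and that $4M^{-0.1}\le1/2$. Summing over the cosets,
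$$\sum_{z\in A(a;2R,4R)}\PP\big(z\text{ is good},\ T[a,b]\cap B(z,\rho)\ne\emptyset\big)\ge cR\rho.$$
Now \eqref{super}, translated to each $z$, gives $\rho\,\pi^*(t,\rho)\le C\Phi$. By \eqref{sub} and \eqref{good},
\begin{equation}\label{iter}
\pi(t,\rho)\le\pi^*(t,\rho)+M^{-1.1}\,\pi(t,\rho/(4M)).
\end{equation}
Thus $f(\rho)=\rho\,\pi(t,\rho)$ satisfies $f(\rho)\le C\Phi+\frac12f(\rho/(4M))$. For $\rho<\rho_1$ we have $f(\rho)\le\rho_1\le C\Phi$. Iterating proves \eqref{phi} for $\rho\le R/10$, and monotonicity of $\pi$ extends it to $\rho\le R$.

In (iii), one inequality is \eqref{sub}. For the other we choose a new, larger value of $M$, the constant in (i) being now fixed. By (i) and \eqref{iter} we can ensure that $\pi^*(t,\rho)\ge\pi(t,\rho)/2$ for $\rho\ge\rho_1$. If $\rho_1\le\rho\le R/11$, then
$$\widehat\pi(\rho,R)\le\PP\big(\widehat I(\rho,R)\cap\cG^+(\rho)\big)+M^{-1.1}\,\widehat\pi(10\rho,R).$$
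Multiply by $\pi(t,\rho)$, and use (i) and \eqref{super}, with $G=B_R$ and $\mathcal P$ the pairs of boundary vertices. For large $M$, the function $\psi(\rho)=\pi(t,\rho)\widehat\pi(\rho,R)$ satisfies
$$\psi(\rho)\le C\pi(t,R)+\tfrac12\psi(10\rho).$$
For $R/11\le\rho\le R$, (i) gives $\psi(\rho)\le C\pi(t,R)$. Iteration proves (iii) for $m\ge\rho_1$. For $t\le m<\rho_1$, put $m'=\min(\rho_1,R)$. Then $\pi(t,m')\ge c$ by (i), so $\psi(m)\le\widehat\pi(m',R)\le C\psi(m')\le C\pi(t,R)$.
\end{proof}

In particular $L_n\asymp n^2\pi(n)$, and therefore
\begin{equation}\label{growth}
c(m/n)^2L_n\le L_m\le C(m/n)L_n\qquad\text{for }1\le m\le n.
\end{equation}
Moreover \eqref{sub} becomes
\begin{equation}\label{rare}
\PP(I(t,R)\cap F)\le C\,(r'/r)\,\PP(F)\,\pi(t,R).
\end{equation}

\section{Bounding the diameter}
\subsection{Upper and lower bounds on lengths}
For $r\ge1$, let $N_r(z)$ be the number of $v\in B(z,4r)$ for which the translate of $I(0,r)$ to $v$ occurs. We first show that
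\begin{equation}\label{third}
\EE N_r(z)^3\le CL_r^3.
\end{equation}
Take three vertices of $B(z,4r)$, with $v_1,v_2$ the closest pair. Put $m=|v_1-v_2|$ and $u=|v_1-v_3|$. The following five sets are disjoint: the balls of radius $m/20$ around $v_1$ and $v_2$, the ball $B(v_3,u/20)$, and the annuli $A(v_1;2m,u/20)$ and $A(v_1;2u,r)$. (Repeated vertices and empty annuli contribute a factor $1$ below.) By Theorem \ref{qm}, all three vertices are counted with probability at most
$$\pi(m/20)^2\,\widehat\pi(2m,u/20)\,\pi(u/20)\,\widehat\pi(2u,r)\le C\pi(m)\pi(u)\pi(r).$$
Theorem \ref{qm}(i) gives $\sum_{v\in B_{8r}}\pi(|v|)\le Cr^2\pi(r)$, and \eqref{third} follows.

\begin{Lemma}\label{upper}
Let $\Lambda\ge1$ and $1/n\le\theta\le2\Lambda$. The maximal length of a path of $T$ contained in $B_{\Lambda n}$, with Euclidean diameter at most $\theta n$, has expectation at most $C_\Lambda\theta^{1/3}L_n$.
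\end{Lemma}
\begin{proof}
Sort the vertices of such a path by their Euclidean distance to the nearer end. Those at a distance in $(r,2r]$ number at most $2\max_zN_r(z)$, where $z$ ranges over an $r$-net of $B_{\Lambda n}$. By \eqref{third} and \eqref{growth},
$$\EE\max_zN_r(z)\le C_\Lambda(n/r)^{2/3}L_r\le C_\Lambda(r/n)^{1/3}L_n.$$
Sum over dyadic $r\le\theta n$. The number of remaining vertices is bounded by a constant.
\end{proof}

\begin{Lemma}\label{lower}
For every $\eta>0$ there is $c_\eta>0$ such that, for large $R$, with probability at least $1-\eta$, all $b\notin B_R$ satisfy $d_T(0,b)\ge c_\eta L_R$.
\end{Lemma}
\begin{proof}
By Theorem \ref{qm}(ii), \eqref{third} and the Paley--Zygmund inequality, there is $c_1>0$ such that
$$\PP\big(|T[0,b]\cap A(2t,4t)|\ge c_1L_t\big)\ge2c_1\qquad\text{whenever }|b|\ge6t.$$
By RSW we can fix $K$ so that, for large $t$, the following holds at level $1/2$ with probability at least $1-c_1$. The annulus $A(t/K,t)$ contains an open circuit $O_1$ inside a closed circuit, and $A(4t,Kt)$ contains a closed circuit inside an open circuit $O_2$.

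On this event, let $P$ be a path from $O_1$ to $O_2$ in the MST of the closed region between them. Let $N$ be the union of the clusters of $O_1$ and $O_2$. The edges of $P$ that are not inside $N$ belong to $T$. For open edges this is because their clusters lie in that region, and for the others it follows from Lemma \ref{det}(iv). By Lemma \ref{det}(v),
$$T[0,b]\cap A(2t,4t)=P\cap A(2t,4t)\qquad\text{for all }b\notin B_{Kt}.$$
So there is an event of probability at least $c_1$, depending only on $A(t/K,Kt)$, on which all these paths have at least $c_1L_t$ vertices. Apply this to $t=RK^{-2j}$ for $1\le j\le k$, where $(1-c_1)^k\le\eta$, and use \eqref{growth}.
\end{proof}

\subsection{Dealing with the small branches}
\begin{Lemma}\label{net}
For $\Lambda\ge1$ and $0<\theta\le1$ there is a finite set $F\subset\CC$ with the following property. For large $n$, with probability at least $1-\theta$, every $v\in B_{\Lambda n}$ is joined to some $[nz]$, $z\in F$, by a path of $T$ of Euclidean diameter at most $C\theta n$.
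\end{Lemma}
\begin{proof}
We work in $B_{(\Lambda+10)n}$. By Theorem \ref{perc}(iii) and Lemma \ref{simple}, we can choose $\ell$ and then $h$, both small multiples of $n$, so that with probability at least $1-\theta/2$:
\begin{itemize}
\item each $A(v;\theta n,4\theta n)$ contains a $p^+(\ell)$-open circuit and a $p^-(\ell)$-closed circuit;
\item $A(z;10h,\ell)$ is $\ell$-simple for each $z$ on the lines of a square grid of mesh $\theta n/10$.
\end{itemize}
Follow $T$ from $v$ to a first vertex $v'$ of its open circuit. By Lemma \ref{det}(i), some $p^+(\ell)$-open path of $T$ leads from $v'$ to distance $\theta n/2$. It meets a grid line at distance at least $\theta n/10$ from both of its ends. By (S) it contains a $p^-(\ell)$-open path of diameter at least $h$, whose cluster has diameter at most $8\theta n$. If that cluster contains a circuit around a point $[nz]$ with $z\in F$, then Lemma \ref{det}(i) gives the required path.

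It remains to choose $F$ so that, with probability at least $1-\theta/2$, all clusters of diameter at least $h$ at level $p^-(\ell)$ contain such a circuit. Each of them crosses one of a bounded number of rectangles with sides of order $h$, say from bottom to top. Explore successive disjoint leftmost open crossings of this rectangle. Every open crossing meets one of them, and their number is tight by RSW and the BK inequality. So it is enough to treat one of them. Given that crossing, the vertices to its right are unexplored.

Cut the rectangle into horizontal strips of height $10u$, where $u\ll h$. In each strip, take a rightmost vertex $z$ of the crossing in the central band of height $u$. Consider an open circuit in $A(z;2u,3u)$, joined by an open path in the band to the right of $z$ to an open circuit in the band around a disc of radius $u/10$. By RSW this configuration has probability at least $c$. Its part in the unexplored region joins the small circuit to the crossing. These trials are conditionally independent across strips, so they all fail with probability at most $(1-c)^{ch/u}$. Take $u/h$ small, and let $F$ be a $u/(20n)$-net.
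\end{proof}

\section{Comparing length and Minkowski content}\label{secswap}
\subsection{A swapping procedure}
An \emph{environment} $\xi$ at radius $R$ consists of the labels outside $B_R$ and two vertices $a,b\notin B_R$. Let $P_\xi(t)$ be the probability that $T[a,b]$ meets $B_t$, when the labels in $B_R$ are random. Then $P_\xi(t)\le\pi(t,R)$. The next theorem says that $P_\xi(t)$ is almost a function of $\xi$ times a function of $t$.

\begin{Theorem}\label{swap}
For every $\eta>0$ there is $K$ such that, for $R\ge K(t+1)$ and all environments $\xi,\xi'$ at radius $R$,
$$\big|P_\xi(0)P_{\xi'}(t)-P_\xi(t)P_{\xi'}(0)\big|\le\eta\,\pi(0,R)\,\pi(t,R).$$
\end{Theorem}
\begin{proof}
Take two independent labellings of $B_R$, completed by $\xi$ and $\xi'$ respectively. Each of these two copies has its own optimal path. Let $F$ be the event that the first path meets $B_0$ and the second meets $B_t$. Let $F'$ be the same event with $0$ and $t$ exchanged. We must compare $\PP(F)$ and $\PP(F')$.

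Let $M$ and $J$ be large. For $1\le k\le J$, choose scales $\rho_k\ge\rho_0(M)$, and put $r_k=\rho_k/M$ and $m_k=r_k/(8M)$. If $K$ is large, we can do this so that the \emph{blocks} $A(m_k,11\rho_k)$ are disjoint, contained in $A(t+1,R)$, and numbered from the outside in.

Call block $k$ \emph{good} if, in both copies, $\cG^-(\rho_k)$ and $\cG^+(\rho_k)$ hold and $A(m_k,r_k/8)$ is a screen. Each of these conditions depends on an annulus of ratio at most $4M$, and fails with probability at most $M^{-1.1}$. So \eqref{rare} gives
\begin{equation}\label{badblock}
\PP(F,\ k\text{ is not good})\le CM^{-0.1}\pi(0,R)\pi(t,R),
\end{equation}
with $C$ independent of $M$.

Let $\Psi_k$ exchange the labels of the two copies in $B_{\rho_k}$. Let $S_k$ be the event that $\Psi_k$ exchanges the intersections of the two paths with $B_{m_k}$, whatever labels are put in $B_{m_k}$ in either copy. This event is invariant under $\Psi_k$. It does not depend on the labels in $B_{m_k}$, so it is also invariant under $\Psi_j$ for $j>k$.

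Let $\tau$ be the smallest $k$ for which $S_k$ holds, with $\tau=\infty$ if there is none. Then $\Psi_\tau$ is a measure-preserving involution of $\{\tau<\infty\}$ that exchanges $F$ and $F'$. Hence
\begin{equation}\label{invol}
\PP(F,\tau<\infty)=\PP(F',\tau<\infty).
\end{equation}

We claim that, for each $k$,
\begin{equation}\label{create}
\PP(F,\ \tau=\infty,\ k\text{ is good})\le C_M\,\PP(F,\ \tau=k).
\end{equation}
Suppose that the event on the left occurs. In each copy, the optimal path is an outer path at scale $\rho_k$. By Lemma \ref{screen}(i), its excursion $\sigma$ in $B_{r_k}$ through a point of its target ($B_0$ or $B_t$) is an inner path.

Now put arbitrary labels $\zeta$ in $B_{m_k}$. By Lemma \ref{screen}(ii), applied in the graph $B_{2r_k}$, neither $\sigma$ nor the $q_1$-open path extending it changes outside $B_{r_k/8}$. The extending path remains $q_1$-open, since the screen provides a bypass of $B_{m_k}$ at a level below $q_1$. So we obtain an inner path $\sigma_\zeta$ with the same ends as $\sigma$.

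Fix the most likely value of the eight rounded points of the two copies. They define four patterns, one for each copy and one for each of the two hybrids produced by $\Psi_k$. The two halves of a pattern were chosen separately. So a given label is of the same type, $Z$ or $Y$, in both configurations that use it. By the Harris inequality, the event $\cB$ that all four configurations display their patterns has probability at least $c_M$.

Apply Lemma \ref{resample} to the pair of copies and the event $\cB$. Then Lemma \ref{glue} applies to all four modified configurations, for every $\zeta$. In each of them the optimal path meets $B_{m_k}$ exactly along $\sigma_\zeta$, where $\sigma_\zeta$ comes from the copy that supplies the labels of $B_{\rho_k}$. So the modified pair is in $F\cap S_k$. The events $S_j$ with $j<k$ are unaffected, because all changes lie in $B_{m_j}$. This proves \eqref{create}.

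Adding \eqref{badblock} and \eqref{create} and averaging over $k$, we obtain
$$\PP(F,\tau=\infty)\le\big(CM^{-0.1}+C_M/J\big)\,\pi(0,R)\pi(t,R).$$
The same bound holds for $F'$. Choose $M$, then $J$, and use \eqref{invol}.
\end{proof}

\subsection{A second moment computation}
For $0\le t\le n$, put
$$\nu_n(t)=\frac1{n^2}\sum_{z\in A(2n,4n)}\PP\big(T[0,[8n]]\cap B(z,t)\ne\emptyset\big).$$
Then $L_n=n^2\nu_n(0)$, and $\nu_n(t)\asymp\pi(t,n)$ by Theorem \ref{qm}(ii).

\begin{Lemma}\label{L2}
Fix $x,y\in\CC$ and $\Lambda\ge1$, and let $\gamma=T[[nx],[ny]]$. Put
$$X_n=\frac{|\gamma\cap B_{\Lambda n}|}{L_n},\qquad Y_{n,\varepsilon}=\frac{|\{v\in B_{\Lambda n}:\gamma\cap B(v,\varepsilon n)\ne\emptyset\}|}{n^2\nu_n(\varepsilon n)}.$$
Then $\lim_{\varepsilon\to0}\limsup_{n\to\infty}\EE|X_n-Y_{n,\varepsilon}|=0$.
\end{Lemma}
\begin{proof}
Write $X_n-Y_{n,\varepsilon}=n^{-2}\sum_{v\in B_{\Lambda n}}D_v$, where
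$$D_v=\frac{\mathbf 1\{v\in\gamma\}}{\nu_n(0)}-\frac{\mathbf 1\{\gamma\cap B(v,\varepsilon n)\ne\emptyset\}}{\nu_n(\varepsilon n)}.$$
Suppose that $R\le n$ and that the ends of $\gamma$ are outside $B(v,R)$. Replacing the two indicators by the translates of $I(0,R)$ and $I(\varepsilon n,R)$, Theorem \ref{qm}(i) gives
\begin{equation}\label{dom}
|D_v|\le D_v^R,\quad\text{where $D_v^R$ depends only on $B(v,R)$ and }\EE D_v^R\le Cn/R.
\end{equation}
So the vertices within distance $\kappa n$ of the ends contribute at most $C\kappa+o(1)$ in $L^1$. Fix a small $\kappa$, and let $V$ be the set of the other vertices. It suffices to show that $n^{-4}\sum_{v,v'\in V}\EE[D_vD_{v'}]$ tends to $0$ as $n\to\infty$ and then $\varepsilon\to0$. Fix $\kappa'<\kappa/8$.

\medskip\noindent\emph{Close pairs.}
Let $m=|v-v'|\le\kappa'n$, and let $t\le t'$ belong to $\{0,\varepsilon n\}$. Consider the probability that $\gamma$ meets both $B(v,t)$ and $B(v',t')$. If $m\le4(t'+1)$, it is at most $\pi(t,\kappa n/2)$. Otherwise it is at most
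$$\pi(t,m/3)\,\pi(t',m/3)\,\widehat\pi(2m,\kappa n/2).$$
By Theorem \ref{qm}, both bounds are at most $C_\kappa\nu_n(t)\nu_n(t')\,n/(m+1)$. Hence the close pairs contribute at most $C_{\kappa,\Lambda}\kappa'$ for large $n$.

\medskip\noindent\emph{Distant pairs.}
Let $|v-v'|>\kappa'n$ and $R=\kappa'n/3$. For small $\delta$, let $Q$ be the event that $A(v;\delta R,R)$ is a screen. By \eqref{dom}, independence and Lemma \ref{screen},
$$\EE\big[|D_vD_{v'}|;Q^c\big]\le\EE D_v^{\delta R}\;\PP(Q^c)\;\EE D_{v'}^R\le C_{\kappa'}\delta^{0.1}.$$
On $Q$, by Lemma \ref{screen}(ii), $D_{v'}$ is determined by the labels outside $B(v,\delta R)$, provided that $\varepsilon<\kappa'/3$. Together with the ends of $\gamma$, these labels form an environment $\xi$ around $v$, and
$$\EE[D_v\mid\xi]=\frac{P_\xi(0)\,\nu_n(\varepsilon n)-P_\xi(\varepsilon n)\,\nu_n(0)}{\nu_n(0)\,\nu_n(\varepsilon n)}.$$
By its definition, $\nu_n(t)$ is the integral of $P_{\xi'}(t)$ against a measure on environments at radius $\delta R$. This measure has bounded mass and does not depend on $t$. Given $\eta>0$, Theorems \ref{swap} and \ref{qm}(i) therefore give $|\EE[D_v\mid\xi]|\le C_{\kappa',\delta}\,\eta$, for small $\varepsilon$ and large $n$. By \eqref{dom},
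$$\big|\EE[D_vD_{v'};Q]\big|\le C_{\kappa',\delta}\,\eta.$$
To conclude, let $\eta$, $\delta$ and $\kappa'$ tend to $0$, in this order.
\end{proof}

\section{Proofs of Theorems \ref{exponent} and \ref{limit}}
Take any sequence $n\to\infty$. By the Skorokhod representation theorem, we may realize the trees so that the convergence in Theorem \ref{gps} is almost sure. For the tree with index $n$, write
$$\gamma^n_{xy}=n^{-1}T[[nx],[ny]],\qquad d_n(x,y)=d_T([nx],[ny])/L_n.$$

\medskip\noindent\textbf{Paths.}
Fix $x$ and $y$. By RSW and Lemma \ref{det}(iii), the following two properties hold with probability close to $1$, uniformly in large $n$. First, all tree paths between points of a given disc stay in a much larger disc. Second, every path of $n^{-1}T$ with ends close enough to $x$ and $y$ is close to $\gamma^n_{xy}$ in Hausdorff distance. So $\gamma^n_{xy}$ converges in probability to a compact set $\gamma_{xy}$, which is the trace of the limiting curves from $x$ to $y$.

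\medskip\noindent\textbf{Distances.}
The boundary of an $\varepsilon$-neighbourhood has Lebesgue measure zero. Hence
$$\nu_n(\varepsilon n)\to\tfrac2{\sqrt3}\,g(\varepsilon),\qquad\text{where }g(\varepsilon):=\EE\,\Leb\big(\gamma_{0,8}^\varepsilon\cap\{2<|z|\le4\}\big),$$
and $g(\varepsilon)>0$ by Theorem \ref{qm}. Likewise $Y_{n,\varepsilon}$ converges in probability to $\Leb(\gamma_{xy}^\varepsilon\cap\{|z|\le\Lambda\})/g(\varepsilon)$. By Lemma \ref{L2}, $X_n$ is Cauchy in probability. Letting $\Lambda\to\infty$, we get
\begin{equation}\label{conv}
d_n(x,y)\longrightarrow d(x,y)=\lim_{\varepsilon\to0}\Leb(\gamma_{xy}^\varepsilon)/g(\varepsilon),
\end{equation}
both limits being in probability. The joint law of these limits does not depend on the chosen sequence. By Lemma \ref{lower} and \eqref{growth}, $d(x,y)>0$ almost surely when $x\ne y$. Tightness of $\Delta_n/L_n$ follows from Lemmas \ref{det}(iii) and \ref{upper}, and tightness of its inverse from Lemma \ref{lower}.

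\medskip\noindent\textbf{The exponent.}
Divided by $L_n$, the distance $d_T(0,[\lambda n])$ converges in law to $d(0,\lambda)$. Divided by $L_{\lambda n}$, it converges to $d(0,1)$. Both limits are positive and finite, so $L_{\lambda n}/L_n$ converges to a positive number. This number is a measurable multiplicative function of $\lambda$, and hence equals $\lambda^s$ for some $s$.

By \eqref{growth}, $s\ge1$. Next put $\ell=\sqrt R$. On $I(0,R)$, either $A(R/4,R/2)$ has no $p^+(\ell)$-open circuit, or a $p^+(\ell)$-open path leads from $0$ to distance $\ell$. Theorem \ref{perc} gives $\pi(R)\le CR^{-c}$, so $s<2$. This proves Theorem \ref{exponent}.

By Theorem \ref{qm} we also have
$$\nu_n(\varepsilon n)\asymp\widehat\pi(\varepsilon n,n)\asymp\frac{\pi(n)}{\pi(\varepsilon n)}\asymp\varepsilon^2\frac{L_n}{L_{\varepsilon n}}.$$
Letting $n\to\infty$ gives $g(\varepsilon)\asymp\varepsilon^{2-s}$.

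\medskip\noindent\textbf{The metric space.}
We show that $\mathcal T_n$ is Cauchy in probability. Fix $\varrho,\eta>0$. By Lemma \ref{lower} and \eqref{growth}, we can choose $\Lambda$ so that, with probability at least $1-\eta$, the vertices within distance $\varrho+1$ of the root of $\mathcal T_n$ lie in $B_{(\Lambda-1)n}$. By Lemmas \ref{net} and \ref{upper}, there is a finite set $F\ni0$ such that, with probability at least $1-\eta$, each vertex of $B_{\Lambda n}$ is within distance $\eta$ in $\mathcal T_n$ of some $[nf]$ with $f\in F$.

Let $n$ and $n'$ be large. Relate $v\in B_{\Lambda n}$ to $v'\in B_{\Lambda n'}$ if, for some $f\in F$, they are within distance $3\eta$ of $[nf]$ and $[n'f]$ respectively. By \eqref{conv}, with probability at least $1-5\eta$, this relation has distortion at most $13\eta$ and covers the two balls of radius $\varrho$. It relates the two roots.

To compare the measures, match $[nz]$ with $[n'z]$ under Lebesgue measure on $\{|z|\le\Lambda\}$. The marginals agree with the vertex masses on $B_{\Lambda n}$ and $B_{\Lambda n'}$ up to $o(1)$ in total variation. By \eqref{conv} and Fubini's theorem, the measure of the set of $z$ for which these two vertices are unrelated tends to $0$ in probability on the events above.

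Since $\eta$ and $\varrho$ are arbitrary, $\mathcal T_n$ is Cauchy in probability for the local GHP metric, and so it converges. Its limit is a limit of real trees, and hence a real tree. Interlacing two sequences shows that the limiting law does not depend on the sequence. Finally, $\mathcal T_n$ is obtained from $\mathcal T_{\lambda n}$ by multiplying distances by $L_{\lambda n}/L_n$ and masses by $\lambda^2$. This gives self-similarity and completes the proof of Theorem \ref{limit}.\qed

\renewcommand\refname{Bibliography}
\end{document}
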